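\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pd}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Determination of coefficients for equations of mixed type]{Determination of coefficients for equations of mixed elliptic-hyperbolic type from Cauchy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global uniqueness in the Calder\'on problem for the Tricomi operator $\pd_y^2+y\pd_x^2$ and, more generally, for $\pd_y^2+\pd_x(yk(x,y)\pd_x)$ with $k$ smooth and positive. The Cauchy data on the boundary of a bounded Lipschitz domain determine a bounded complex potential on both sides of the sonic line $y=0$. No smallness, analyticity or well-posedness is assumed. We also determine a scalar factor in the principal part. The proof extends complex geometric optics solutions with a cubic phase across the sonic line, by means of a Carleman estimate valid in both regions at once.
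\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $k\in\mathcal C^\infty(\R^2)$ be positive. We set
\[K(x,y)=y\,k(x,y),\qquad P=\pd_y^2+\pd_x(K\pd_x),\]
and we consider, for $q\in L^\infty(\Omega;\C)$, the equation
\begin{equation}\label{eq}(P+q)u=0\quad\text{in }\Omega.\end{equation}
It is elliptic for $y>0$ and hyperbolic for $y<0$, and it degenerates on the \emph{sonic line} $y=0$. The case $k=1$ is the Tricomi equation, and the case $k=k(y)$ is the Chaplygin equation. We ask whether the boundary values of the solutions of \eqref{eq} determine $q$.

\subsection{Set of data and obstructions}
Which boundary value problems are well posed for \eqref{eq} depends on the shape of $\Omega$ (see \cite{LMP,Mo}). We therefore work with Cauchy data. If $u\in H^1(\Omega)$ solves \eqref{eq}, its conormal derivative $\mathcal Nu=K\nu_1u_x+\nu_2u_y\in H^{-1/2}(\pd\Omega)$ is defined by
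\begin{equation}\label{conormal}\langle \mathcal Nu,w\rangle=\int_\Omega(u_yw_y+Ku_xw_x-quw)\,dxdy,\quad w\in H^1(\Omega).\end{equation}
Our set of data is
\[C_q=\{(u_{|\pd\Omega},\mathcal Nu):\ u\in H^1(\Omega),\ (P+q)u=0\}.\]

The problem does not split into an elliptic and a hyperbolic one, because nothing is measured on the sonic line and $q$ is unknown on both sides of it. Propagation of singularities is not sufficient either. The null bicharacteristics of $P$ project to a one-parameter family of cusped curves in $\{y\leq0\}$. Integrals of $q$ along these curves form a function of one variable, and they do not see the elliptic region.

\subsection{Physical and mathematical motivations}
Operators of this form govern transonic flow, the elliptic and hyperbolic regions being the subsonic and supersonic ones \cite{Be,Mo}. Our problem is the determination of an inhomogeneity of such a medium from its boundary. Mathematically, $P$ is the basic example of an operator that changes type. It is thus the first case to consider when one tries to join the elliptic and the hyperbolic theories of inverse boundary value problems.

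\subsection{Known results}
For elliptic equations, global uniqueness goes back to \cite{SU} in dimension at least three, and to \cite{Na} for conductivities in the plane. Bukhgeim \cite{Bu} treated planar potentials by means of holomorphic phases with a critical point. His result was extended to $L^p$ potentials for $p>2$ in \cite{BIY}, for $p>4/3$ in \cite{BTW}, and recently for $p>1$ in \cite{Fe} and in independent work of C\^arstea and Wang reported there. Partial data in the plane were treated in \cite{IUY}. For wave equations, potentials depending on all the variables were determined in \cite{St,Is} and, in one space dimension, in \cite{Ni}. In all these works the equation has a fixed type.

Inverse problems for equations of mixed type have been studied for a long time, see for instance \cite{Me,Kh}. The results known to us concern sources or coefficients depending on one variable. The closest work to ours is that of Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU} on operators of real principal type, where the Tricomi operator is one of the examples. For smooth potentials, they recover the Taylor series at suitable boundary points and the integrals along null bicharacteristics. They obtain global uniqueness for real-analytic potentials. As far as we know, global uniqueness has remained open for non-analytic potentials, even for $k=1$ and $q\in\mathcal C_0^\infty(\Omega)$.

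\subsection{Main results}
Our first result settles this question.

\begin{Thm}\label{t1}
Let $q_1,q_2\in L^\infty(\Omega;\C)$. If $C_{q_1}=C_{q_2}$, then $q_1=q_2$.
\end{Thm}

The second concerns the principal part. For a positive $c\in\mathcal C^{1,1}(\overline\Omega)$, let $C^c$ be the set of pairs $(u_{|\pd\Omega},c\,\mathcal Nu)$, where $u\in H^1(\Omega)$ solves
\[\pd_y(c\,u_y)+\pd_x(cKu_x)=0\]
and the conormal derivative is defined weakly as above.

\begin{Thm}\label{t2}
Let $c_1,c_2\in\mathcal C^{1,1}(\overline\Omega)$ be positive, with $c_1=c_2$ and $\nabla c_1=\nabla c_2$ on $\pd\Omega$. If $C^{c_1}=C^{c_2}$, then $c_1=c_2$.
\end{Thm}

Both follow from the density in $L^1(\Omega)$ of the span of products of solutions.

\begin{Thm}\label{t3}
Let $q_1,q_2,f\in L^\infty(\Omega;\C)$. Assume that
\begin{equation}\label{orth}\int_\Omega fu_1u_2\,dxdy=0\end{equation}
for all $u_j\in H^1(\Omega)$ solving $(P+q_j)u_j=0$, $j=1,2$. Then $f=0$.
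\end{Thm}

We first show that $f=0$ in the elliptic region. In a conformal coordinate $z$ which maps the sonic line to the real axis, we use the phase $(z-t)^3/3+s(z-t)$. It is real on the sonic line and has one critical point above it. We multiply the corresponding solutions by an amplitude which is bounded on the support of $f$ and is $O(\lambda^{-M})$ near the sonic line, where $\lambda$ is the large parameter. The solutions can then be cut off before they reach this line. The error is removed by a Carleman estimate which holds across the sonic line with a fixed polynomial loss. Thus no asymptotic expansion is needed where the type changes. In the hyperbolic region we then use Runge approximation and a Volterra inequality.

Several ingredients come from earlier work. The use of a critical point is due to \cite{Bu}, and we average over its position as in \cite{BIY}. Holomorphic phases that are real on a part of the boundary appear in \cite{IUY}. Exponential factors which single out the edge of the support are used in \cite{DKSU,FK}. Remainder terms are built from Carleman estimates by duality in \cite{KSU} for elliptic equations and in \cite{HK} for wave equations. Our use of Runge approximation follows \cite{AU}. The multiplier $\pd_y$ is classical for mixed equations \cite{Mo}, and so are Volterra arguments for hyperbolic inverse problems in two variables \cite{Ni}. The new points are the Carleman estimate of Theorem \ref{carl} and the extension procedure of Section \ref{ext}.

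\subsection{Outline}
Section 2 contains an energy estimate, a regularity lemma and the conformal coordinate. In Section 3 we prove the Carleman estimate and deduce solvability and Runge approximation. Sections 4 and 5 prove Theorem \ref{t3} in the elliptic and in the hyperbolic region. Theorems \ref{t1} and \ref{t2} are derived in Section 6.

\section{Preliminary results}
Changing $k$ away from $\overline\Omega$, we assume that $k=1$ outside a compact set. We extend $q$, $q_j$ and $f$ by zero. We fix $R$ such that $\overline\Omega\subset B_0:=(-R/2,R/2)^2$, and we set $B=(-R,R)^2$ and $B_-=B\cap\{y<0\}$. Norms without a subscript are $L^2$ norms. We will use Friedrichs' lemma in the following form: if $v\in H^1_{loc}$ and $Pv\in L^2_{loc}$, then the mollifications $v_\delta$ of $v$ satisfy $Pv_\delta\to Pv$ in $L^2_{loc}$.

For smooth $v$ with bounded support, an integration by parts in $x$ gives
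\begin{equation}\label{mult}
\frac d{dy}\int_\R(|v_y|^2-K|v_x|^2)\,dx=2\,\mathrm{Re}\int_\R\overline{v_y}\,Pv\,dx-\int_\R K_y|v_x|^2dx.
\end{equation}

\begin{lem}\label{energy}
Let $v\in H^1_{loc}(\{y<0\})$ vanish outside a bounded set $S$, and assume that $(P+q)v\in L^2(\{y<0\})$. Then
\[\norm{v}_{H^1(\{y<0\})}\leq C\norm{(P+q)v}_{L^2(\{y<0\})},\]
where $C$ depends only on $k$, $S$ and $\norm q_\infty$.
\end{lem}
\begin{proof}
Let $v$ be smooth and put $E(y)=\int_\R(|v_y|^2-K|v_x|^2+|v|^2)dx$ for $y<0$. Since $K_y=k+yk_y\geq c-C|K|$ with $c>0$, formula \eqref{mult} gives
\[E'+c\int_\R|v_x|^2dx\leq CE+\int_\R|(P+q)v|^2dx.\]
Gronwall's inequality yields the estimate on $\{y<y_1\}$, with a constant independent of $y_1<0$. By Friedrichs' lemma this extends to the given $v$. We then let $y_1\to0$.
\end{proof}

\begin{lem}\label{reg}
Let $s\in\R$. If $v$ is a compactly supported distribution and $Pv\in H^s(\R^2)$, then $v\in H^{s+1}(\R^2)$. Moreover,
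\begin{equation}\label{apriori}\norm v\leq C(\norm{Pv}_{H^{-1}}+\norm v_{H^{-1}}),\quad v\in\mathcal C_0^\infty(B_0).\end{equation}
\end{lem}
\begin{proof}
By H\"ormander's propagation theorem \cite[Theorem 26.1.4]{Ho}, $v$ is microlocally in $H^{s+1}$ at non-characteristic points. It is so along a null bicharacteristic as soon as it is so at one point of it. It is therefore enough to check that each null bicharacteristic leaves the support of $v$.

On the characteristic set $\eta^2+K\xi^2=0$ we have $\xi\neq0$ and $y\leq0$, and $\eta=0$ only when $y=0$. The flow satisfies $\dot y=2\eta$, and $\dot\eta=-k\xi^2<0$ when $y=0$. So $\eta$ vanishes at most once, and in one direction $y$ is eventually negative and decreasing. There the projected curve solves $dx/dy=\pm\sqrt{-K}$ and continues to $y=-\infty$. This proves the first claim. Estimate \eqref{apriori} follows from the case $s=-1$ and the closed graph theorem.
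\end{proof}

On $\{y>0\}$ we use the metric $g=K^{-1}dx^2+dy^2$, with volume form $dV=K^{-1/2}dxdy$. We have
\begin{equation}\label{lap}
|\nabla_gv|^2=K|v_x|^2+|v_y|^2,\qquad P-\Delta_g=\frac{K_x}2\pd_x+\frac{K_y}{2K}\pd_y.
\end{equation}
The Gauss curvature of $g$ is $\mathcal K=-K^{1/2}\pd_y^2(K^{-1/2})$, which is $O(y^{-2})$ on $B$.

\begin{lem}\label{conf}
There is a homeomorphism $z=X+iY$ of $\{y\geq0\}$ onto the closed upper half plane which is a smooth diffeomorphism for $y>0$, with $g=e^{2\omega}|dz|^2$ for some smooth $\omega$. Moreover, $Y\leq Cy^\kappa$ on $\overline B\cap\{y\geq0\}$ for some $\kappa>0$.
\end{lem}
\begin{proof}
Put $w=x+i\eta$ with $\eta=\frac23y^{3/2}$. Then $Kg=dx^2+k\,d\eta^2$, which is conformal to $|dw+\beta\,d\overline w|^2$ with $\beta=(1-\sqrt k)/(1+\sqrt k)$. Extend $\beta$ evenly in $\eta$. It is real and $\sup|\beta|<1$. By the measurable Riemann mapping theorem \cite{AIM}, there is a unique quasiconformal homeomorphism $z$ of $\C$ with $z_{\overline w}=\beta z_w$ which fixes $0$ and $1$. It is locally H\"older continuous, and it is a smooth diffeomorphism where $\beta$ is smooth. Uniqueness gives $z(\overline w)=\overline{z(w)}$. Hence $z$ preserves the real axis and, being orientation preserving, the upper half plane. The bound on $Y$ follows from H\"older continuity.
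\end{proof}

For $k=1$ one can take $z=x+\frac23iy^{3/2}$. From now on $\pd=\pd_z$, $\db=\pd_{\overline z}$ and $\Delta=4\pd\db$.

\section{A Carleman estimate across the sonic line}

\subsection{The estimate}

\begin{Thm}\label{carl}
Let $\varphi$ be a real function on $B$ such that
\[\varphi=0\ \text{ for }y\leq0,\qquad\Delta_g\varphi=0\ \text{ and }\ |\varphi|\leq C_0y^\kappa\ \text{ for }y>0.\]
There are $C$, $N$ and $\lambda_0$, depending only on $k$, $R$, $C_0$, $\kappa$ and $\norm q_\infty$, such that
\begin{equation}\label{carla}
\norm{e^{\lambda\varphi}v}\leq C|\lambda|^N\norm{e^{\lambda\varphi}(P+q)v}
\end{equation}
for all $v\in\mathcal C_0^\infty(B)$ and all $\lambda\in\R$ with $|\lambda|\geq\lambda_0$.
\end{Thm}

\begin{proof}
Put $\eps=|\lambda|^{-1/\kappa}$, so that $|\lambda\varphi|\leq4^\kappa C_0$ for $y\leq4\eps$. We write
\[\mathcal G=\norm{e^{\lambda\varphi}(P+q)v},\qquad n(i,j)=\eps^{-1}\norm{v_y}_{L^2(i\eps<y<j\eps)}+\eps^{-2}\norm v_{L^2(i\eps<y<j\eps)}.\]
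The constants $C$ in Steps 1 to 3 are independent of $\lambda$ and of the parameter $A$ introduced in Step 2.

\emph{Step 1: the hyperbolic region.} Lemma \ref{energy} gives
\begin{equation}\label{s1}\norm v_{L^2(B_-)}\leq C\mathcal G,\qquad n(-1,0)\leq C\eps^{-2}\mathcal G.\end{equation}

\emph{Step 2: a layer around the sonic line.} Let $A\geq1$ and $\Lambda=A/\eps$. Let $u\in\mathcal C_0^\infty(B\cap\{-\eps<y<4\eps\})$ and $w=e^{-\Lambda y}u$. Then $e^{-\Lambda y}Pu=(P+\Lambda^2)w+2\Lambda w_y$. Integrating \eqref{mult} in $y$, we find
\[\norm{e^{-\Lambda y}Pu}^2=\norm{(P+\Lambda^2)w}^2+4\Lambda^2\norm{w_y}^2+2\Lambda\int K_y|w_x|^2dxdy.\]
For small $\eps$ we have $K_y>0$ in the layer, so $2\Lambda\norm{w_y}\leq\norm{e^{-\Lambda y}Pu}$. We also have $\norm w\leq5\eps\norm{w_y}$ and $e^{-\Lambda y}u_y=w_y+\Lambda w$. It follows that
\[\eps^{-1}\norm{e^{-\Lambda y}u_y}+\eps^{-2}\norm{e^{-\Lambda y}u}\leq C\norm{e^{-\Lambda y}Pu}.\]
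For small $\eps$ we may replace $P$ by $P+q$, at the cost of doubling $C$.

Take $u=\chi(y/\eps)v$, where $\chi\in\mathcal C_0^\infty(-1,4)$ equals $1$ on $[0,3]$. Since
\begin{equation}\label{comm}[P,\chi(y/\eps)]v=2\eps^{-1}\chi'(y/\eps)v_y+\eps^{-2}\chi''(y/\eps)v,\end{equation}
we obtain
\[e^{-2A}n(0,2)\leq C\big(e^A\mathcal G+e^An(-1,0)+e^{-3A}n(3,4)\big).\]
With \eqref{s1}, this gives
\begin{equation}\label{s2}n(0,2)\leq Ce^{3A}\eps^{-2}\mathcal G+Ce^{-A}n(3,4).\end{equation}

\emph{Step 3: the elliptic region.} Let $u\in\mathcal C_0^\infty(B\cap\{y>0\})$ and let $h$ be real and smooth. We work first in the coordinate $z$. The operator $L=\db-\db h$ satisfies $[L^*,L]=\frac12\Delta h$. This gives H\"ormander's inequality
\[\int e^{2h}|\db u|^2dXdY\geq\frac12\int(\Delta h)e^{2h}|u|^2dXdY,\]
and the same holds with $\pd$ in place of $\db$. We add these two inequalities. We also apply them to $\pd u$ and $\db u$ respectively, with the weight $h-\omega$, and add the results. Since $|\nabla u|^2=2(|\pd u|^2+|\db u|^2)$ and $\mathcal K=-\Delta_g\omega$, we get
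\begin{align}
\int e^{2h}|\nabla_gu|^2dV&\geq2\int(\Delta_gh)e^{2h}|u|^2dV,\label{h1}\\
\int e^{2h}|\Delta_gu|^2dV&\geq2\int(\Delta_gh+\mathcal K)e^{2h}|\nabla_gu|^2dV.\label{h2}
\end{align}

Let $\ell=\sup|k_y/k|$ and choose $\vartheta(y)$ with $\vartheta'=-e^{-\ell y}/y$. On $B\cap\{y>0\}$ we have $\vartheta=-\log y+O(1)$ and, by \eqref{lap},
\[\Delta_g\vartheta=e^{-\ell y}\Big(\frac3{2y^2}+\frac\ell y+\frac{k_y}{2ky}\Big)\geq\frac c{y^2},\qquad|\Delta_g\log y|\leq\frac C{y^2},\]
with $c=e^{-\ell R}$. Put $W=e^{\lambda\varphi+m\vartheta}$. We use \eqref{h2} with $e^h=W$ and \eqref{h1} with $e^h=W/y$. Since $\varphi$ is harmonic, for $m$ large independently of $\lambda$ we obtain, in $L^2(dV)$,
\[\norm{W\Delta_gu}^2\geq cm\norm{Wy^{-1}\nabla_gu}^2\geq(cm)^2\norm{Wy^{-2}u}^2.\]
By \eqref{lap}, $|(P+q-\Delta_g)u|\leq C(y^{-1}|\nabla_gu|+y^{-2}|u|)$. So we can fix $m$ such that, still in $L^2(dV)$,
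\[\norm{Wy^{-1}\nabla_gu}+\norm{Wy^{-2}u}\leq\norm{W(P+q)u}.\]

The measure $W^2dV$ is comparable to $e^{2\lambda\varphi}y^{-2m'}dxdy$, where $m'=m+\frac14$. We take $u=\chi(y/\eps)v$, where now $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Using \eqref{comm} and multiplying by $\eps^{m'}$, we find
\begin{equation}\label{s3}
n(3,4)+\eps^{m'}\norm{e^{\lambda\varphi}v}_{L^2(y>2\eps)}\leq C\big(\mathcal G+n(1,2)\big).
\end{equation}

\emph{Step 4: conclusion.} We insert \eqref{s2} in \eqref{s3} and fix $A$ so large that $n(3,4)$ is absorbed. Then \eqref{s2} and \eqref{s3} give
\[n(0,2)+\eps^{m'}\norm{e^{\lambda\varphi}v}_{L^2(y>2\eps)}\leq C\eps^{-2}\mathcal G.\]
Together with \eqref{s1}, this proves \eqref{carla} with $N=(m'+2)/\kappa$.
\end{proof}

\subsection{Solvability and Runge approximation}

\begin{prop}\label{solv}
Under the assumptions of Theorem \ref{carl}, for every $G\in L^2(B)$ there is $\rho\in L^2(B)$ such that $(P+q)\rho=G$ in $B$ and
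\[\norm{e^{\lambda\varphi}\rho}\leq C|\lambda|^N\norm{e^{\lambda\varphi}G}.\]
\end{prop}
\begin{proof}
By \eqref{carla} with $-\lambda$ in place of $\lambda$, the linear form $e^{-\lambda\varphi}(P+q)v\mapsto\int Gv$, $v\in\mathcal C_0^\infty(B)$, is well defined and has norm at most $C|\lambda|^N\norm{e^{\lambda\varphi}G}$ on a subspace of $L^2(B)$. We extend it to $L^2(B)$ and represent it by $e^{\lambda\varphi}\rho$. Since $P+q$ is its own transpose, $\rho$ solves the equation.
\end{proof}

\begin{lem}\label{uniq}
If $v\in L^2(\R^2)$ is supported in $\overline{B_0}$ and $(P+q)v=0$ in $\R^2$, then $v=0$.
\end{lem}
\begin{proof}
By Lemma \ref{reg}, $v\in H^1$. We apply \eqref{carla} with $\varphi=0$ to the mollifications of $v$ and use Friedrichs' lemma.
\end{proof}

\begin{prop}\label{runge}
Let $F\in L^2(\R^2)$ vanish outside $\Omega$. Assume that $\int Fu=0$ for every solution $u\in H^1(\Omega)$ of \eqref{eq}.
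\begin{enumerate}
\item[(i)] Then $\int Fu=0$ for every $u\in L^2(B)$ solving $(P+q)u=0$ in $B$.
\item[(ii)] If $F=0$ for $y>0$, then $\int Fu=0$ for every $u\in H^1(B_-)$ solving $(P+q)u=0$ in $B_-$.
\end{enumerate}
\end{prop}
\begin{proof}
We first claim that
\begin{equation}\label{neg}\norm v\leq C\norm{(P+q)v}_{H^{-1}},\quad v\in\mathcal C_0^\infty(B_0).\end{equation}
Otherwise there are $v_n$ with $\norm{v_n}=1$ and $(P+q)v_n\to0$ in $H^{-1}$. Along a subsequence, $v_n$ and $qv_n$ converge in $H^{-1}$ by Rellich's theorem. By \eqref{apriori}, $v_n$ then converges in $L^2$, and its limit contradicts Lemma \ref{uniq}.

Any $u\in H^1(\R^2)$ which annihilates $(P+q)\mathcal C_0^\infty(B_0)$ solves \eqref{eq}, and so annihilates $F$. By the Hahn--Banach theorem, $F$ lies in the $H^{-1}$ closure of $(P+q)\mathcal C_0^\infty(B_0)$. By \eqref{neg}, $F=(P+q)w$ for some $w\in L^2$ supported in $\overline{B_0}$. By Lemma \ref{reg}, $w\in H^1$.

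The mollifications $w_\delta$ belong to $\mathcal C_0^\infty(B)$ for small $\delta$, and $(P+q)w_\delta\to F$ in $L^2$. This proves (i).

In case (ii), $w$ solves on $\{y>0\}$ a homogeneous elliptic equation with smooth principal part and bounded potential, and it vanishes outside $\overline{B_0}$. By unique continuation, $w=0$ for $y>0$. Hence $w\in H^1_0(B_-)$. Extending $u$ evenly in $y$ to an element of $H^1(B)$, we obtain
\[\int Fu=-\int_{B_-}(w_yu_y+Kw_xu_x-qwu)\,dxdy=0.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{t3} in the elliptic region}
We assume \eqref{orth} and prove that $f=0$ for $y>0$. We apply Proposition \ref{runge}(i) first with $F=fu_2$ and $q=q_1$, and then with $F=fu_1$ and $q=q_2$. This shows that \eqref{orth} holds for all $u_j\in L^2(B)$ solving $(P+q_j)u_j=0$ in $B$.

For $y>0$, write $dxdy=J\,dXdY$ and $\gamma=\sqrt K$. Since the Dirichlet integral is conformally invariant, $JPu=\mathrm{div}_z(\gamma\nabla_zu)$. Setting $u=\gamma^{-1/2}v$, we get
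\begin{equation}\label{liou}
J(P+q_j)u=\gamma^{1/2}(\Delta+V_j)v,\qquad V_j=-\gamma^{-1/2}\Delta\gamma^{1/2}+Jq_j/\gamma.
\end{equation}
Moreover, $fu_1u_2\,dxdy=Fv_1v_2\,dXdY$ with $F=Jf/\gamma$. The functions $V_j$ and $F$ are locally bounded in $\{Y>0\}$.

Suppose that $F\neq0$, and let $Y_0>0$ be the essential supremum of $Y$ on $\{F\neq0\}$. We fix $R'$ such that $|z|<R'$ on $\overline B\cap\{y\geq0\}$, and we set
\[D=(-R',R')\times(Y_0/4,R'),\qquad\Pi=(-R',R')\times(Y_0^2/4,4Y_0^2).\]
For $p=(t,s)\in\Pi$ we define
\begin{align*}
\Phi_p&=\tfrac13(z-t)^3+s(z-t),\\
\varphi_p&=\mathrm{Im}\,\Phi_p=Y\big((X-t)^2+s-Y^2/3\big),\\
\psi_p&=2\,\mathrm{Re}\,\Phi_p=2(X-t)\big((X-t)^2/3+s-Y^2\big).
\end{align*}
We extend $\varphi_p$ by zero to $y\leq0$. By Lemma \ref{conf}, it satisfies the assumptions of Theorem \ref{carl} uniformly in $p$. Let $N$ be an exponent given by that theorem for both $q_1$ and $q_2$. For large $\lambda>0$ we put
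\[M=N+3,\qquad\mu=\frac{2M}{Y_0}\log\lambda.\]
In this section, constants are independent of $\lambda$ and $p$.

\subsection{Complex geometric optics solutions away from the sonic line}
We set
\[E_1=e^{i\lambda\Phi_p-i\mu(z-iY_0)},\qquad E_2=e^{i\lambda\overline{\Phi_p}+i\mu(\overline z+iY_0)}.\]
The function $E_1$ is holomorphic and $E_2$ is antiholomorphic. They satisfy
\begin{equation}\label{size}
e^{\lambda\varphi_p}|E_1|=e^{-\lambda\varphi_p}|E_2|=e^{\mu(Y-Y_0)},\qquad E_1E_2=e^{i\lambda\psi_p}e^{2\mu(Y-Y_0)}.
\end{equation}
We denote by $\db^{-1}$ and $\pd^{-1}$ the Cauchy transforms over $D$:
\[\db^{-1}h(z')=\frac1\pi\int_D\frac{h(z)}{z'-z}\,dXdY,\qquad\pd^{-1}h=\overline{\db^{-1}\overline h}.\]
They are bounded from $L^\infty(D)$ to $\mathcal C^{1/2}(\overline D)$, from $L^3(D)$ to $L^\infty(D)$, and from $L^2(D)$ to $H^1(D)$, see \cite{AIM}.

\begin{lem}\label{osc}
Let $\sigma=\lambda\psi_p\pm2\mu X$. For $h\in\mathcal C^{1/2}(\overline D)$,
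\begin{equation}\label{osc1}\norm{\db^{-1}(e^{-i\sigma}h)}_{L^\infty(D)}\leq C\lambda^{-1/6}\norm h_{\mathcal C^{1/2}}.\end{equation}
For $h\in L^\infty(D)$ independent of $p$,
\begin{equation}\label{osc2}\norm{\db^{-1}(e^{i\lambda\psi_p}h)}_{L^2(\Pi\times D)}\leq C\lambda^{-9/10}\norm h_\infty.\end{equation}
The same estimates hold for $\pd^{-1}$.
\end{lem}
\begin{proof}
Fix $z'\in D$. For \eqref{osc1}, let $\norm h_{\mathcal C^{1/2}}=1$ and put $H(z)=\mathbf 1_D(z)h(z)/(z'-z)$. Then $\norm{H(\cdot+\tau)-H}_{L^1}\leq C|\tau|^{1/2}$ for real $\tau$ with $|\tau|\leq1$. So the mollification $H_\delta$ of $H$ in the variable $X$ satisfies
\[\norm{H-H_\delta}_{L^1}\leq C\delta^{1/2},\qquad\norm{\pd_XH_\delta}_{L^1}\leq C\delta^{-1/2}.\]
Since $\pd_X^3\sigma=4\lambda$, van der Corput's lemma gives $|\int_Ie^{-i\sigma}dX|\leq C\lambda^{-1/3}$ for every interval $I$ and every $Y$. Integrating by parts in $X$, we obtain
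\[\Big|\int e^{-i\sigma}H\,dXdY\Big|\leq C(\delta^{1/2}+\lambda^{-1/3}\delta^{-1/2}).\]
The choice $\delta=\lambda^{-1/3}$ gives \eqref{osc1}.

For \eqref{osc2}, we note that, up to a term independent of $z$,
\[\psi_p=\tfrac23\mathrm{Re}\,z^3-2t(X^2-Y^2)+2(t^2+s)X.\]
The map $(t,s)\mapsto(-t,t^2+s)$ is injective and preserves area. The map $z\mapsto(X^2-Y^2,X)$ is injective on $D$, with Jacobian $2Y\geq Y_0/2$. By Plancherel's theorem,
\[\Big\|\int_De^{i\lambda\psi_p}H\,dXdY\Big\|_{L^2(\Pi)}\leq C\lambda^{-1}\norm H_{L^2(D)}\]
for any $H$ independent of $p$. We apply this to the restriction of $h(z)/(z'-z)$ to $|z-z'|>1/\lambda$. The remaining disc contributes at most $C\lambda^{-1}\norm h_\infty$. So the $L^2(\Pi)$ norm of $\db^{-1}(e^{i\lambda\psi_p}h)(z')$ is at most $C\lambda^{-1}(\log\lambda)^{1/2}\norm h_\infty$, uniformly in $z'$.
\end{proof}

\begin{prop}\label{cgo}
For large $\lambda$ and $j=1,2$, there are solutions $v_j=E_j(1+r_j)$ of $(\Delta+V_j)v_j=0$ in $D$ such that
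\[\norm{r_j}_{L^\infty(D)}+\norm{r_j}_{H^1(D)}\leq C.\]
Moreover, for every $h\in L^\infty(D)$ independent of $p$,
\begin{equation}\label{rem}
\int_\Pi\Big|\int_Dhe^{i\lambda\psi_p}(r_1+r_2+r_1r_2)\,dXdY\Big|\,dp\leq C\lambda^{-6/5}\norm h_\infty.
\end{equation}
\end{prop}
\begin{proof}
Let $\sigma=\lambda\psi_p-2\mu X$, so that $E_1=e^{i\sigma}\overline{E_1}$. Then
\[(\Delta+V_1)(E_1w)=\overline{E_1}\big(4\pd(e^{i\sigma}\db w)+e^{i\sigma}V_1w\big).\]
It is enough to solve $r_1=T(1+r_1)$, where
\[Tw=-\tfrac14\db^{-1}\big(e^{-i\sigma}\pd^{-1}(e^{i\sigma}V_1w)\big).\]
By \eqref{osc1}, the norm of $T$ on $L^\infty(D)$ is $O(\lambda^{-1/6})$. So $r_1=(1-T)^{-1}T1$ exists for large $\lambda$, depends continuously on $p$, and satisfies $\norm{r_1}_\infty\leq2\norm{T1}_\infty\leq C$. The $H^1$ bound follows from the equation for $r_1$.

The function $\pd^{-1}(e^{i\sigma}V_1)$ is bounded, and by \eqref{osc2} it is $O(\lambda^{-9/10})$ in $L^2(\Pi\times D)$. Hence it is $O(\lambda^{-3/5})$ in $L^3(\Pi\times D)$. As $\db^{-1}$ maps $L^3(D)$ to $L^\infty(D)$, we deduce that
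\begin{equation}\label{r3}\Big(\int_\Pi\norm{r_1}_{L^\infty(D)}^3dp\Big)^{1/3}\leq C\lambda^{-3/5}.\end{equation}
It follows that $H=\pd^{-1}(e^{i\sigma}V_1(1+r_1))$ is $O(\lambda^{-3/5})$ in $L^2(\Pi\times D)$. By Fubini's theorem,
\[\int_Dhe^{i\lambda\psi_p}r_1\,dXdY=\frac14\int_D\db^{-1}(he^{i\lambda\psi_p})\,e^{-i\sigma}H\,dXdY.\]
By \eqref{osc2} and the Cauchy--Schwarz inequality, this is $O(\lambda^{-3/2}\norm h_\infty)$ in $L^1(\Pi)$.

We construct and estimate $r_2$ in the same way, exchanging $\pd$ and $\db$ and taking $\sigma=\lambda\psi_p+2\mu X$. Finally, \eqref{r3} and its analogue for $r_2$ bound the term $r_1r_2$ in \eqref{rem}.
\end{proof}

\subsection{Extension across the sonic line}\label{ext}
Let $\chi=\chi(Y)$ be smooth, with $\chi=0$ for $Y\leq Y_0/3$ and $\chi=1$ for $Y\geq Y_0/2$. We define $u_j^0=\chi\gamma^{-1/2}v_j$ on the part of $B\cap\{y>0\}$ where $Y>Y_0/4$, and $u_j^0=0$ on the rest of $B$. By \eqref{liou},
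\[G_j:=(P+q_j)u_j^0=J^{-1}\gamma^{1/2}(2\chi'\pd_Yv_j+\chi''v_j).\]
On the support of $G_j$ we have $Y\leq Y_0/2$, so $e^{\mu(Y-Y_0)}\leq\lambda^{-M}$. Since $|\nabla E_j|\leq C\lambda|E_j|$, formula \eqref{size} and Proposition \ref{cgo} give
\[\norm{e^{\lambda\varphi_p}G_1}+\norm{e^{-\lambda\varphi_p}G_2}\leq C\lambda^{1-M}.\]
Proposition \ref{solv}, used with $\lambda$ and with $-\lambda$, provides $\rho_j\in L^2(B)$ such that $(P+q_j)\rho_j=G_j$ and
\[\norm{e^{\lambda\varphi_p}\rho_1}+\norm{e^{-\lambda\varphi_p}\rho_2}\leq C\lambda^{N+1-M}=C\lambda^{-2}.\]

The functions $u_j=u_j^0-\rho_j$ solve $(P+q_j)u_j=0$ in the whole of $B$, so they satisfy \eqref{orth}. By \eqref{size} and the definition of $Y_0$, the functions $e^{\lambda\varphi_p}u_1^0$ and $e^{-\lambda\varphi_p}u_2^0$ are uniformly bounded on $\{f\neq0\}$. Therefore $|\int fu_1^0u_2^0\,dxdy|\leq C\lambda^{-2}$, that is,
\[\Big|\int_Dh_\lambda e^{i\lambda\psi_p}(1+r_1)(1+r_2)\,dXdY\Big|\leq C\lambda^{-2},\qquad h_\lambda=\chi^2Fe^{2\mu(Y-Y_0)}.\]
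The function $h_\lambda$ does not depend on $p$, and it is bounded uniformly in $\lambda$ because $F=0$ for $Y>Y_0$. By \eqref{rem},
\begin{equation}\label{key}
\int_\Pi\Big|\int_Dh_\lambda e^{i\lambda\psi_p}dXdY\Big|\,dp\leq C\lambda^{-6/5}.
\end{equation}

\subsection{Completion of the proof for $y>0$}
Put $\delta=Y_0/(40M)$. Let $\beta\in\mathcal C_0^\infty(\Pi)$ be supported in $\{|\sqrt s-Y_0|<\delta\}$, and set
\[\beta_\lambda(t,s)=\beta(t,s)e^{2\mu(Y_0-\sqrt s)}.\]
Since $e^{2\mu\delta}=\lambda^{1/10}$, the function $\beta_\lambda$ and each of its derivatives are $O(\lambda^{1/8})$. So $\widetilde\beta_\lambda(t,\tau)=\int\beta_\lambda(t,s)e^{i\tau s}ds$ satisfies
\[|\widetilde\beta_\lambda|+|\pd_t\widetilde\beta_\lambda|\leq C\lambda^{1/8}(1+|\tau|)^{-5}.\]
With $\tau=2\lambda(X-t)$ we have $\lambda\psi_p=\tau(s-Y^2)+\tau^3/(12\lambda^2)$. By Fourier inversion, uniformly on $D$,
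\begin{align*}
\lambda\int_\Pi\beta_\lambda e^{i\lambda\psi_p}dp&=\frac12\int_\R e^{-i\tau Y^2+i\tau^3/(12\lambda^2)}\,\widetilde\beta_\lambda\Big(X-\frac\tau{2\lambda},\tau\Big)d\tau\\
&=\pi\beta_\lambda(X,Y^2)+O(\lambda^{-7/8}).
\end{align*}
We multiply by $h_\lambda$ and integrate over $D$. By \eqref{key}, the left hand side becomes $O(\lambda^{1+1/8-6/5})$, which tends to zero. On the right hand side, $h_\lambda\beta_\lambda(X,Y^2)=F\beta(X,Y^2)$. Letting $\lambda\to\infty$, we obtain
\[\int_DF(X,Y)\beta(X,Y^2)\,dXdY=0.\]
As $\beta$ is arbitrary, $F=0$ for $|Y-Y_0|<\delta$. This contradicts the definition of $Y_0$. Hence $f=0$ for $y>0$.

\section{Proof of Theorem \ref{t3} in the hyperbolic region}
We now know that $f=0$ for $y>0$. Applying Proposition \ref{runge}(ii) twice, we see that \eqref{orth} holds for all $u_j\in H^1(B_-)$ solving $(P+q_j)u_j=0$ in $B_-$.

\subsection{Characteristic coordinates}
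For $y<0$ put $\gamma=\sqrt{-K}$. Let $a(x,y)$ and $b(x,y)$ be the abscissas at which the curves $dx/dy=\gamma$ and $dx/dy=-\gamma$ through $(x,y)$ reach the sonic line. These functions are smooth, and
\[a_x>0,\qquad b_x>0,\qquad a_y=-\gamma a_x,\qquad b_y=\gamma b_x.\]
If $a>b$, the two curves descending from $(a,0)$ and $(b,0)$ approach each other at a rate comparable to $|y|^{1/2}$, so they meet exactly once. Thus $(a,b)$ is a diffeomorphism of $\{y<0\}$ onto $\{a>b\}$, and $a-b$ is comparable to $|y|^{3/2}$.

We have $dxdy=J\,dadb$ with $J=(2\gamma a_xb_x)^{-1}$, and
\[(u_yw_y+Ku_xw_x)\,dxdy=-\gamma(u_aw_b+u_bw_a)\,dadb.\]
Hence $u=\gamma^{-1/2}v$ solves $(P+q_j)u=0$ if and only if
\begin{equation}\label{hyp}v_{ab}=V_jv,\qquad V_j=\gamma^{-1/2}(\gamma^{1/2})_{ab}+\frac{Jq_j}{2\gamma}.\end{equation}
Moreover, $fu_1u_2\,dxdy=Fv_1v_2\,dadb$ with $F=Jf/\gamma$. The functions $V_j$ and $F$ are locally bounded in $\{a>b\}$, and $F$ has bounded support.

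\subsection{Solutions whose product is supported in a cone}
Fix $d_0>0$. Let $(a_0,b_0)$ be a point of the support of $F$ with $d:=a_0-b_0\geq d_0$. For $0<\eps<1$, choose smooth functions $h_1,h_2$ with integral $1$ and values in $[0,2/\eps]$, supported in $(a_0,a_0+\eps)$ and $(b_0-\eps,b_0)$ respectively.

\begin{lem}\label{cone}
There are solutions $v_1,v_2$ of \eqref{hyp} in $\{a>b\}$, with potentials $V_1,V_2$, such that:
\begin{enumerate}
\item[(i)] $\gamma^{-1/2}v_j\in H^1(B_-)$;
\item[(ii)] $v_1v_2$ vanishes outside $\Gamma=\{a\geq a_0,\ b\leq b_0\}$;
\item[(iii)] $|v_1-h_1(a)|+|v_2-h_2(b)|\leq C$ on $\Gamma\cap\mathrm{supp}\,F$, where $C$ may depend on $d_0$ but not on $(a_0,b_0)$ or $\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
For $a>b$, let $\mathcal T(a,b)$ be the closed triangle with vertex $(a,b)$ whose sides are parallel to the coordinate axes and whose base lies on the line $a-b=d/2$. It is a compact subset of $\{a>b\}$. The Volterra equations
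\[v_1(a,b)=h_1(a)-\iint_{\mathcal T(a,b)}V_1v_1,\qquad v_2(a,b)=h_2(b)-\iint_{\mathcal T(a,b)}V_2v_2\]
are solved by iteration. Their solutions are locally Lipschitz and satisfy \eqref{hyp}. Moreover, $v_j(a,b)=0$ if $h_j$ vanishes on the base of $\mathcal T(a,b)$.

In particular, $u_j=\gamma^{-1/2}v_j$ has bounded support in $\{-2R\leq y<0\}$. Let $\chi(y)$ be smooth, equal to $0$ for $y\leq-2R$ and to $1$ for $y\geq-R$. Then $(P+q_j)(\chi u_j)=2\chi'\pd_yu_j+\chi''u_j$ belongs to $L^2$, and Lemma \ref{energy} gives (i).

In the region $a-b\geq d/2$, the support property shows that $v_1=0$ for $a\leq a_0$ and $v_2=0$ for $b\geq b_0$. In the region $a-b<d/2$, it shows that $v_1=0$ for $b\leq a_0-d/2$ and $v_2=0$ for $a\geq b_0+d/2$. Since $a_0-d/2=b_0+d/2$ and $a>b$, one of these last two conditions always holds. This proves (ii).

For (iii), fix a triangle $\mathcal T_0$ of the above kind, contained in $\{a-b\geq d/2\}$ and containing $\Gamma\cap\mathrm{supp}\,F$. Its size and the bounds of $V_j$ on it can be chosen to depend only on $d_0$. Let $e(a)$ be the supremum of $|v_1(a,b)-h_1(a)|$ over those $b$ with $(a,b)\in\mathcal T_0$, with $e(a)=0$ if there are none. The integral equation gives
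\[e(a)\leq C\int_{-\infty}^a(h_1+e)\,da'\leq C+C\int_{-\infty}^ae\,da'.\]
By Gronwall's inequality, $e\leq C$. The function $v_2$ is treated in the same way, integrating in $b$ from $+\infty$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t3}}
For $\tau>0$, let $m(\tau)$ be the essential supremum of $|F|$ on $\{a-b\geq\tau\}$. This function is finite and nonincreasing, and it vanishes for large $\tau$. By \eqref{orth} and Lemma \ref{cone}, $\int_\Gamma Fv_1v_2\,dadb=0$. Therefore
\[\Big|\int_\Gamma Fh_1(a)h_2(b)\,dadb\Big|\leq C\int_\Gamma|F|\big(h_1(a)+h_2(b)+1\big)\,dadb.\]
The terms containing $h_1$ and $h_2$ on the right are each at most $C\int_d^\infty m(\tau)d\tau$. The last term is at most $C\int_d^\infty(\tau-d)m(\tau)d\tau$, which obeys the same bound because $m$ has bounded support.

If $(a_0,b_0)$ is a Lebesgue point of $F$, the left hand side tends to $|F(a_0,b_0)|$ as $\eps\to0$. Thus $|F(a_0,b_0)|\leq C\int_{a_0-b_0}^\infty m(\tau)d\tau$ for almost every $(a_0,b_0)$ with $a_0-b_0\geq d_0$. Taking the essential supremum, we get
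\[m(\tau)\leq C\int_\tau^\infty m(\tau')\,d\tau',\quad\tau\geq d_0.\]
By Gronwall's inequality, $m=0$ on $[d_0,\infty)$. Since $d_0>0$ is arbitrary, $f=0$ for $y<0$. This completes the proof of Theorem \ref{t3}.\qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\textbf{Proof of Theorem \ref{t1}.} Let $u_j\in H^1(\Omega)$ solve $(P+q_j)u_j=0$. There is a solution $\widetilde u$ of $(P+q_2)\widetilde u=0$ with the same Cauchy data as $u_1$. By the symmetry of \eqref{conormal},
\[\langle\mathcal Nu_1,u_2\rangle=\langle\mathcal N\widetilde u,u_2\rangle=\langle\mathcal Nu_2,\widetilde u\rangle=\langle\mathcal Nu_2,u_1\rangle.\]
Writing the first and the last term by means of \eqref{conormal}, we obtain \eqref{orth} with $f=q_1-q_2$. Theorem \ref{t3} gives $q_1=q_2$.\qed

\medskip
\textbf{Proof of Theorem \ref{t2}.} Put $\sigma_j=\sqrt{c_j}$ and $q_j=-\sigma_j^{-1}P\sigma_j\in L^\infty(\Omega)$. For $v=\sigma_ju$ we have
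\[\pd_y(c_ju_y)+\pd_x(c_jKu_x)=\sigma_j(P+q_j)v,\qquad\mathcal Nv=\sigma_j^{-1}(c_j\mathcal Nu)+u\,\mathcal N\sigma_j.\]
The boundary values of $\sigma_j$ and $\nabla\sigma_j$ do not depend on $j$, so $C_{q_1}=C_{q_2}$. By Theorem \ref{t1}, $q_1=q_2=:q$. Then $\sigma_1-\sigma_2$ solves \eqref{eq} with zero Cauchy data. Its extension by zero solves $(P+q)v=0$ in $\R^2$, and it vanishes by Lemma \ref{uniq}. Hence $c_1=c_2$.\qed

\begin{thebibliography}{99}
\bibitem{AU} H. Ammari, G. Uhlmann, Reconstruction of the potential from partial Cauchy data for the Schr\"odinger equation, Indiana Univ. Math. J. 53 (2004).
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.
\bibitem{Be} L. Bers, \emph{Mathematical Aspects of Subsonic and Transonic Gas Dynamics}, Wiley, 1958.
\bibitem{BIY} E. Bl{\aa}sten, O. Imanuvilov, M. Yamamoto, Stability and uniqueness for a two-dimensional inverse boundary value problem for less regular potentials, Inverse Probl. Imaging 9 (2015).
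\bibitem{BTW} E. Bl{\aa}sten, L. Tzou, J.-N. Wang, Uniqueness for the inverse boundary value problem with singular potentials in 2D, Math. Z. 295 (2020).
\bibitem{Bu} A. L. Bukhgeim, Recovering a potential from Cauchy data in the two-dimensional case, J. Inverse Ill-Posed Probl. 16 (2008).
\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, On the linearized local Calder\'on problem, Math. Res. Lett. 16 (2009).
\bibitem{Fe} A. Feizmohammadi, The planar Calder\'on problem for $L^p$ potentials, arXiv:2609.28047.
\bibitem{FK} A. Feizmohammadi, K. Krupchyk, Complex geometric optics and the local Calder\'on problem, arXiv:2612.48908.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.
\bibitem{HK} G. Hu, Y. Kian, Determination of singular time-dependent coefficients for wave equations from full and partial data, Inverse Probl. Imaging 12 (2018).
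\bibitem{IUY} O. Imanuvilov, G. Uhlmann, M. Yamamoto, The Calder\'on problem with partial data in two dimensions, J. Amer. Math. Soc. 23 (2010).
\bibitem{Is} V. Isakov, Completeness of products of solutions and some inverse problems for PDE, J. Differential Equations 92 (1991).
\bibitem{KSU} C. Kenig, J. Sj\"ostrand, G. Uhlmann, The Calder\'on problem with partial data, Ann. of Math. 165 (2007).
\bibitem{Kh} I. A. Khadzhi, Inverse problem for equations of mixed type with Lavrent'ev--Bitsadze operator, Mat. Zametki 91 (2012).
\bibitem{LMP} D. Lupo, C. S. Morawetz, K. R. Payne, On closed boundary value problems for equations of mixed elliptic-hyperbolic type, Comm. Pure Appl. Math. 60 (2007).
\bibitem{Me} A. G. Megrabov, \emph{Forward and Inverse Problems for Hyperbolic, Elliptic and Mixed Type Equations}, VSP, 2003.
\bibitem{Mo} C. S. Morawetz, Mixed equations and transonic flow, J. Hyperbolic Differ. Equ. 1 (2004).
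\bibitem{Na} A. Nachman, Global uniqueness for a two-dimensional inverse boundary value problem, Ann. of Math. 143 (1996).
\bibitem{Ni} L. P. Nizhnik, \emph{Inverse Scattering Problems for Hyperbolic Equations} (in Russian), Naukova Dumka, 1991.
\bibitem{OSSU} L. Oksanen, M. Salo, P. Stefanov, G. Uhlmann, Inverse problems for real principal type operators, Amer. J. Math. 146 (2024); arXiv:2001.07599.
\bibitem{St} P. Stefanov, Uniqueness of the multi-dimensional inverse scattering problem for time dependent potentials, Math. Z. 201 (1989).
\bibitem{SU} J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987).
\end{thebibliography}

\end{document}
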